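\documentclass{amsart}
\usepackage{amssymb,enumerate,url}
\usepackage[all]{xy}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

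\title[Homological stability for maps to complete intersections]{Homological stability for holomorphic maps from varieties of any dimension to complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using a resolution by particles of bounded charge, we extend Segal's theorem on spaces of rational maps to sources of any dimension and targets cut out by equations. We show that the holomorphic maps from a smooth projective variety $Y$ to a smooth complete intersection $X$ approximate the continuous maps in a range that grows linearly with their degree, provided that $\dim X$ is large compared with $\dim Y$ and $\deg X$. We deduce the same for all smooth targets of small degree, and we obtain rational homological stability for these spaces of holomorphic maps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
This paper generalizes Segal's stability theorem for spaces of rational functions. Let $Y$ and $X\subset\PP^{n-1}$ be smooth connected complex projective varieties and let $\alpha\in H^2(Y;\Z)$. We write $\Map_\alpha(Y,X)$ for the space of continuous maps that pull the hyperplane class back to $\alpha$, and $\Hol_\alpha(Y,X)$ for the subspace of holomorphic maps. Segal \cite{Se} proved that if $Y$ is a curve and $X$ is a projective space, then the inclusion
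\[\Hol_\alpha(Y,X)\hookrightarrow\Map_\alpha(Y,X)\]
is a homology isomorphism in a range that grows with $\alpha$.

Our main result is that the same holds, on homotopy groups, for every $Y$ and every smooth complete intersection $X$ whose dimension is large compared with its degree and with the dimension of $Y$.

\subsection{Spaces of holomorphic maps}
Segal expected his theorem to hold for many other targets. When the source is a curve this has been studied extensively. There are results for Grassmannians \cite{Ki}, toric varieties \cite{Gu} and certain other varieties with a dense orbit \cite{BHM}, and there is a general conjecture of Cohen, Jones and Segal \cite{CJS}. See \cite{Ta} for a survey of recent progress.

Our subject is the case $\dim Y\geq2$, where much less is known. Mostovoy \cite{Mo1,Mo2} treated maps between projective spaces. Mostovoy and Munguia-Villanueva \cite{MM} allowed the target to be toric, and Aumonier \cite{Au2} allowed any source, with target a projective space. See \cite[Section 1]{Au2} for a discussion of the problem of higher-dimensional sources. In each of these cases a map is a tuple of sections subject to an \emph{open} condition, so that one studies the complement of a discriminant in a vector space. To our knowledge the problem has been open for all other targets, even quadrics of large dimension. For a hypersurface, the space of maps is cut out by non-linear equations, and their number grows with the degree.

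\subsection{Stability for complete intersections}
Let $X\subset\PP^{n-1}$ be a smooth complete intersection of $R\geq1$ hypersurfaces whose degrees lie between $2$ and $k$ and take $\nu$ distinct values. Let $m=\dim Y\geq1$ and put
\[\Delta=\bigl(5(m+1)R^2k^{2m+1}\bigr)^{\nu}.\]

\begin{theorem}\label{thmmain}
Suppose that $n\geq\Delta^3$. Let $\beta,\eta\in H^2(Y;\Z)$ be classes of holomorphic line bundles, and let $q\geq1$ be such that $q\eta$ is the class of a very ample line bundle. There is a constant $\gamma$ such that for all large $j$ the inclusion
\[\Hol_{\beta+j\eta}(Y,X)\hookrightarrow\Map_{\beta+j\eta}(Y,X)\]
is $\lfloor\frac{j}{8q\Delta}-\gamma\rfloor$-connected.
\end{theorem}

The variety $X$ need not be general, and the bound on $n$ depends on $Y$ only through its dimension. For a hypersurface of degree $k$ it reads $n\geq125(m+1)^3k^{6m+3}$. We have not tried to optimize this bound or the slope. One should expect a bound of at least $k^m$, since for $n<k^m$ the expected dimension of the space of maps tends to $-\infty$ with $j$.

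Smooth varieties of small degree are complete intersections, so we can drop that hypothesis.

\begin{corollary}\label{corsmalldegree}
For all $m\geq1$ and $\delta\geq2$ there is a number $d_0$ with the following property. If $X$ has degree $\delta$ and dimension at least $d_0$, and $\eta$ is an ample class on a variety $Y$ of dimension $m$, then the connectivity of $\Hol_{j\eta}(Y,X)\hookrightarrow\Map_{j\eta}(Y,X)$ grows at least linearly with $j$.
\end{corollary}

\subsection{Rational homological stability}
There is no evident map from $\Hol_{j\eta}(Y,X)$ to $\Hol_{(j+1)\eta}(Y,X)$. However, Theorem \ref{thmmain} lets us compare these spaces through the continuous maps.

\begin{theorem}\label{thmrational}
Suppose that $n\geq\Delta^3$ and that $\eta$ is ample. For each $i$, the isomorphism class of $H_i(\Hol_{j\eta}(Y,X);\Q)$ is independent of $j$ once $j$ is large.
\end{theorem}

\subsection{Particles of bounded charge}
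The proof has parallels with the work of Kupers and Miller \cite{KM} on spaces of charged particles that are allowed to merge. They resolve such a space by auxiliary data of non-zero but bounded charge, and control the resolution by a connectivity estimate that is linear in the charge. They identify the stable homology with that of a space of sections. When there is no stabilization map, they compare components after rationalizing. We follow this last step in Section \ref{secrational}, although their theorems do not apply here.

The obstacle is that a holomorphic map on a variety of dimension at least two is not a configuration of particles. We find the particles in the \emph{dual of the space of equations}. A map to $X$ is given by a tuple $g$ of sections satisfying an equation $f(g)=0$ in a vector space $E$. To each functional $\lambda\in E^*$ we assign a charge, and we prove three things about it.
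\begin{enumerate}[(i)]
\item The dimension of the space of functionals of charge $r$ is at most linear in $r$.
\item A functional of small charge is a finite configuration of particles in $Y$, labeled by functionals on jets.
\item If $\lambda$ has charge $r$, then $\lambda\circ f$ is non-degenerate in at least $nr/\Delta$ directions.
\end{enumerate}
Together these show that the non-zero functionals contribute nothing in a range. As a result the equations can be traded for an open condition, to which Aumonier's $h$-principle \cite{Au1} applies.

\subsection{Structure of the paper}
Section \ref{secdef} sets up the spaces of sections and defines charge. Section \ref{seccharge} proves (i)--(iii) and deduces dimension estimates. In Section \ref{secstab} we build the resolution and prove stability for a fixed line bundle. In Section \ref{secpic} we let the line bundle vary and prove Theorem \ref{thmmain}. Theorem \ref{thmrational} is proven in Section \ref{secrational}.

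\subsection{Related work}
Sorting the functionals on a space of equations into two ranges is the circle method. Browning and Sawin \cite{BS} made it geometric in order to study the $\ell$-adic cohomology of spaces of rational curves on affine hypersurfaces. Our charge generalizes their Hankel rank. We replace their Fourier transform by the Fourier--Sato transform \cite[Section 3.7]{KS}. For the source $\PP^1$, Hase-Liu \cite{HaL} obtained a codimension estimate that is linear in a rank, by degenerating the Jacobian equations. This is the closest precedent for Lemma \ref{lemonedegree}. The resolution of the base locus is the truncated simplicial resolution of Vassiliev and Mostovoy \cite{Va,Mo2}.

The circle method has been applied to higher-dimensional sources by Browning and Yamagishi \cite{BY} and by Mishra \cite{Mi}. They study the irreducibility and dimension of spaces of maps from $\PP^2$ and $\PP^m$ to a hypersurface. For maps of degree $e$ the hypothesis in \cite{Mi} is $n>2^k(k-1)\binom{ke+m-1}{m-1}$, which for a given $X$ covers only finitely many degrees. A stability theorem requires a hypothesis that is independent of the degree.

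\section{Definition of the section spaces and of charge}\label{secdef}
In this section we fix notation and define charge. Let $F=(F_1,\ldots,F_R):\C^n\to\C^R$ be the equations of $X$, of degrees $k_1,\ldots,k_R$, and let $X^\circ=F^{-1}(0)\setminus\{0\}$. The derivative of $F$ is surjective along $X^\circ$. We put
\[M=2m+1,\qquad c=2k^M,\]
and we assume from now on that $n\geq\Delta^3$. We will use without comment that $\Delta\geq80$, $c\leq\Delta/5$, $2m+1\leq\Delta$, $n\geq2R$ and $n-R-2m\geq4$. We write $\dim$ for complex dimension and $\dim_\R$ for real dimension.

\subsection{Compactly supported cohomology}
For a locally compact space $T$, let $\tau(T)$ be the largest $i$ with $H^i_c(T;\Z)\neq0$. If all these groups vanish, we call $T$ \emph{null} and put $\tau(T)=-\infty$. A product with $[0,\infty)$ is null. In particular, so is a closed half-space. We use the following standard facts about locally compact semialgebraic sets.
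\begin{enumerate}[(i)]
\item We have $\tau(T)\leq\dim_\R T$, with equality for complex algebraic sets, and $\tau(T\times T')\leq\tau(T)+\tau(T')$.
\item Let $T'\subset T$ be closed. Then $H^i_c(T)\to H^i_c(T')$ is an isomorphism for $i>\tau(T\setminus T')$, and $H^i_c(T\setminus T')\to H^i_c(T)$ is an isomorphism for $i>\tau(T')+1$. Given a finite filtration of $T$ by closed sets, $\tau(T)$ is at most the maximum of $\tau$ over the successive differences.
\item If all fibers of a continuous map $T\to T'$ satisfy $\tau\leq i$, then $\tau(T)\leq i+\dim_\R T'$. If all fibers are null, then so is $T$. The last statement holds for all locally compact Hausdorff spaces.
\end{enumerate}
We also need the theorem that a local complete intersection has maximal rectified homotopical depth \cite{HL}, in the following form.

\begin{theorem}[Hamm, L\^e]\label{thmhamm}
Let $W$ be a complex local complete intersection of pure dimension, and let $W'\subset W$ be a closed algebraic subset of codimension at least $j$. Then the pair $(W,W\setminus W')$ is $(j-1)$-connected.
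\end{theorem}

For example, $X^\circ$ is $(n-R-2)$-connected.

\subsection{Two neighborhoods of the cone}
We will use two open cones that are homotopy equivalent to $X^\circ$. On the first $F$ is a projection, and the second has a complement of small dimension.

\begin{lemma}\label{lemcones}
There are closed semialgebraic $\C^\times$-invariant sets $\{0\}\subset C_0\subset C\subset\C^n$ with the following properties, where $N=\C^n\setminus C$.
\begin{enumerate}[(i)]
\item We have $X^\circ\subset N$, the map $F|_N$ is a submersion, and there is a homeomorphism $N\cong X^\circ\times\C^R$ under which $F$ is the projection.
\item We have $\dim_\R C_0\leq n+R$, and $C\setminus C_0$ is null. In particular $\tau(C)\leq n+R$.
\item The inclusion $X^\circ\hookrightarrow\C^n\setminus C_0$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=\prod k_\rho$, and for $v\in\C^R$ let $\|v\|=(\sum|v_\rho|^{2\kappa/k_\rho})^{1/2\kappa}$. Put $N=\{x:\|F(x)\|<\epsilon|x|\}$. The restriction of $F$ to the unit sphere is a submersion along its zero set. By homogeneity, for small $\epsilon$ the map
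\[N\to\{(v,s)\in\C^R\times\R:\|v\|<\epsilon s\},\qquad x\mapsto(F(x),|x|)\]
is a proper submersion, hence a fiber bundle. Its base is homeomorphic over $\C^R$ to $\C^R\times(0,\infty)$, so the bundle is trivial. This proves (i).

Consider the exhaustion $\psi=-\log(\|F(x)\|/|x|)$ of $\PP^{n-1}\setminus X$. We may assume that $-\log\epsilon$ is a regular value, so that $W=\PP(C)=\{\psi\leq-\log\epsilon\}$ is a compact manifold with boundary. The Levi form of $\psi$ is positive on the kernel of the derivative of $[F_\rho^{\kappa/k_\rho}]:\PP^{n-1}\setminus X\to\PP^{R-1}$, and this kernel has dimension at least $n-R$. So the critical points of a small Morse perturbation of $\psi$ have index at most $n+R-2$. The resulting handle decomposition gives a spine of dimension at most $n+R-2$ in the interior of $W$, which is a subcomplex of a smooth triangulation of $\PP^{n-1}$.

To make the spine semialgebraic, embed $\PP^{n-1}$ as a real algebraic submanifold of Euclidean space. Replace the triangulation by its secant approximation on a suitable fine subdivision, followed by the nearest point retraction. This is again a triangulation \cite[Sections 8--9]{Mu}, it is semialgebraic, and it is uniformly close to the old one. We obtain a compact semialgebraic set $\Sigma\subset W$ of dimension at most $n+R-2$ whose inclusion is a homotopy equivalence. Let $C_0$ be the cone over $\Sigma$. The intersections of $C_0$ and $C$ with the unit sphere are compact and their inclusion is a homotopy equivalence. This proves (ii).

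By (ii) and Poincar\'e duality, $N\hookrightarrow\C^n\setminus C_0$ is a homology equivalence. Both spaces are simply connected, so (iii) follows from (i).
\end{proof}

\subsection{Spaces of sections}\label{subsecsections}
Fix an embedding $\iota:Y\hookrightarrow\PP^M$, and let $S_j$ be the space of forms of degree $j$ in $x_0,\ldots,x_M$. Fix the class $\beta_0$ of a holomorphic line bundle, and assume that every holomorphic line bundle $L_0$ of class $\beta_0$ is globally generated.

Given such an $L_0$, choose sections $w_0,\ldots,w_m$ without a common zero. For $1\leq d\leq k$ the sections $w_i^d$ define an exact sequence
\[0\to\cN_d\to\cO_{\PP^M}^{m+1}\to\iota_*L_0^d\to0.\]
The Hilbert polynomial of $\cN_d$ depends only on $\beta_0$ and $d$. Subsheaves of $\cO^{m+1}_{\PP^M}$ with a given Hilbert polynomial have bounded regularity, by a theorem of Mumford \cite[Theorem 5.3]{Ni}. So there is an $e_0\geq32\Delta$, independent of $L_0$ and the $w_i$, such that for $j\geq e_0$ the sheaf $\cN_d(j)$ is globally generated, $L_0^d(j)$ has no higher cohomology, and
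\begin{equation}\label{eqspan}
H^0(L_0^d(j))=\sum_iw_i^dS_j.
\end{equation}

Until the end of Section \ref{secstab} we fix $e\geq e_0$ and $L=L_0(e)$. The sections of $L$ surject onto its restriction to any subscheme of $Y$ of length at most $e+1$, because this is true for $S_e$ and $L_0$ is globally generated. We put
\[A=H^0(L)^n,\qquad E=\bigoplus_\rho H^0(L^{k_\rho}),\qquad a=\dim A,\qquad b=\dim E,\]
and define $f:A\to E$ by $f(g)=F(g)$.

\begin{definition}
Let $V=f^{-1}(0)$. Let $U\subset V$ consist of the $g$ that vanish nowhere on $Y$, and let $U'\subset U$ consist of those at which the derivative of $f$ is surjective. Let $\Gamma_L$ be the space of nowhere vanishing \emph{continuous} sections $g$ of $L^{\oplus n}$ with $F(g)=0$.
\end{definition}

The space $\Gamma_L$ is the space of sections of a bundle with fiber $X^\circ$, so it is simply connected. Conditions such as $g(y)\in C$ make sense because $C$ is $\C^\times$-invariant.

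\subsection{Charge}
For $d\geq2$ and $\ell\in S_{de}^*$, let $\rk\ell$ be the rank of the pairing $(h,h')\mapsto\ell(hh')$ on $S_e\times S_{(d-1)e}$, and let $K(\ell)\subset S_e$ be its left kernel. A functional $\lambda=(\lambda_\rho)\in E^*$ has \emph{components} $\lambda_{\rho i}\in S^*_{k_\rho e}$, given by $\lambda_{\rho i}(s)=\lambda_\rho(w_i^{k_\rho}s)$. They determine $\lambda$ by \eqref{eqspan}.

\begin{definition}
The \emph{charge} of $\lambda$ is $\sum_{\rho,i}\rk\lambda_{\rho i}$. We put $K_\lambda=\bigcap_{\rho,i}K(\lambda_{\rho i})$.
\end{definition}

The codimension of $K_\lambda$ in $S_e$ is at most the charge. Only the zero functional has charge zero, and the functionals of charge at most $r$ form a closed algebraic set. For a subspace $H\subset S_e$ we write $A_H=\sum_i(w_iH)^n\subset A$.

\begin{lemma}\label{leminvariance}
If $H\subset K(\lambda_{\rho i})$ for all $i$, then $g\mapsto\lambda_\rho(F_\rho(g))$ is invariant under translation by $A_H$. In particular $\lambda\circ f$ is invariant under $A_{K_\lambda}$.
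\end{lemma}

\begin{proof}
Let $d=k_\rho$ and $h\in H^n$. The difference $F_\rho(g+w_jh)-F_\rho(g)$ lies in $H\cdot H^0(L_0^d((d-1)e))$. By \eqref{eqspan} this space is $\sum_iw_i^dHS_{(d-1)e}$, on which $\lambda_\rho$ vanishes.
\end{proof}

\section{Estimates in terms of charge}\label{seccharge}
This section contains the algebraic part of the argument. We first state the three properties of charge, then prove them, and finally apply them to the dimension of $V$ and its subsets.

\subsection{Statement of results}
A polynomial on a vector space is \emph{non-degenerate} if it has degree at least two and its leading form has no critical point other than $0$. By convention, functions on the zero space are non-degenerate.

\begin{proposition}\label{propcount}
The functionals of charge $r$ form a set of dimension at most $cr$.
\end{proposition}

\begin{proposition}\label{propsmall}
If $\lambda$ has charge $r\leq e/2$, then there is a subscheme $Z\subset Y$ of length at most $r$ such that $\lambda$ factors through the restriction $E\to\bigoplus_\rho H^0(Z,L^{k_\rho})$.
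\end{proposition}

\begin{proposition}\label{proplarge}
Let $\lambda$ have charge $r$, and let $H\subset S_e$ have codimension at most $p$. There is a linear subspace $B\subset A_H$ with
\[\dim B\geq n(r/\Delta-2p)\]
such that $\lambda\circ f$ is non-degenerate on every coset of $B$ in $A$.
\end{proposition}

We will encode a monomial of degree $j$ by the sequence $0\leq u_1\leq\cdots\leq u_M\leq j$, where $u_i$ is the sum of the exponents of $x_0,\ldots,x_{i-1}$. Multiplication of monomials is addition of sequences. Replacing a factor $x_i$ by $x_{i-1}$ raises $u_i$ by one and changes nothing else. Inequalities and floors of sequences are taken termwise.

\subsection{Counting functionals of bounded charge}
We use the usual description of the tangent spaces of catalecticant loci \cite{IK}.

\begin{proof}[Proof of Proposition \ref{propcount}]
Since $\lambda$ is determined by its components, it suffices to show that for $2\leq d\leq k$ the locus of $\ell\in S_{de}^*$ of rank $r$ has dimension at most $cr$. Let $K\subset S_e$ and $K'\subset S_{(d-1)e}$ be the kernels of the pairing defined by $\ell$. Both have codimension $r$. A tangent vector to the manifold of pairings of rank $r$ vanishes on $K\times K'$. So it suffices to bound the codimension of the span $KK'\subset S_{de}$.

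Write a monomial $u$ of degree $de$ as the sum of $\lfloor u/d\rfloor$ and $u-\lfloor u/d\rfloor$. These are monomials of degrees $e$ and $(d-1)e$. If they are lexicographic leading monomials of elements of $K$ and $K'$ respectively, then $u$ is the leading monomial of an element of $KK'$. The map $u\mapsto\lfloor u/d\rfloor$ is at most $d^M$-to-one, and $u\mapsto u-\lfloor u/d\rfloor$ is at most $2^M$-to-one. Hence $KK'$ has codimension at most $(d^M+2^M)r\leq cr$.
\end{proof}

\subsection{Functionals of small charge}
The use of Gotzmann's theorem below follows Buczy\'nska and Buczy\'nski \cite{BB}. Let $\phi$ be the Hilbert function of the quotient by a homogeneous ideal generated in degrees at most $j$, and suppose that $\phi(j)\leq j$. Macaulay's theorem says that $\phi(j+1)\leq\phi(j)$. Gotzmann's persistence theorem says that if equality holds, then $\phi$ is constant from $j$ on. See \cite[Sections 4.2--4.3]{BH}.

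\begin{proof}[Proof of Proposition \ref{propsmall}]
We apply this to the ideal $J$ generated by $K_\lambda$, for which $\phi(e)\leq r$. The function $\phi$ is non-increasing from $e$ on, and it drops at every step until it becomes constant. So from $e+r$ on it is a constant $r'\leq r$. Thus $J$ defines a subscheme $Z'\subset\PP^M$ of length $r'$.

Let $d=k_\rho$. The forms of degree $de$ vanishing on $Z'$ contain $J_{de}$ and have the same codimension $r'$, so the two spaces are equal. Each $\lambda_{\rho i}$ vanishes on $J_{de}$. Hence the pullback of $\lambda_\rho$ to $S_{de}^{m+1}$ factors through $H^0(\cO_{Z'}(de))^{m+1}$.

This pullback also vanishes on $H^0(\cN_d(de))$. That space surjects onto $\cN_d(de)\otimes\cO_{Z'}$, because $\cN_d(e)$ is globally generated and $S_{(d-1)e}$ surjects onto its restriction to $Z'$. So $\lambda_\rho$ factors through the cokernel $\iota_*L^d\otimes\cO_{Z'}$, and we take $Z=Z'\cap Y$.
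\end{proof}

\subsection{Functionals of large charge}
We start with the equations of a single degree.

\begin{lemma}\label{lemonedegree}
Let $I=\{\rho:k_\rho=d\}$ be non-empty, and let $\ell_\rho\in S_{de}^*$ for $\rho\in I$. The critical locus of the form $Q(h)=\sum_{\rho\in I}\ell_\rho(F_\rho(h))$ on $S_e^n$ has codimension at least $n\max_\rho\rk\ell_\rho/(2Rk^M)$.
\end{lemma}

\begin{proof}
This is a degeneration argument. For a subspace $\cK\subset S_{(d-1)e}\otimes\C^I$ of codimension $r$, let $\Psi(\cK)$ be the cone of those $h\in S_e^n$ with $(\partial_jF_\rho(h))_{\rho\in I}\in\cK$ for $j=1,\ldots,n$. The critical locus of $Q$ is $\Psi(\cK)$, where $\cK$ is the kernel of
\[S_{(d-1)e}\otimes\C^I\to S_e^*,\qquad(s_\rho)\mapsto\sum_\rho\ell_\rho(s_\rho\cdot-).\]
This kernel has codimension at least $\max_\rho\rk\ell_\rho$. So it suffices to show that $\Psi(\cK)$ always has codimension at least $nr/(2Rk^M)$.

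The function $\dim\Psi(\cK)$ on the Grassmannian is upper semicontinuous, and it is invariant under $GL_{M+1}(\C)$. By Borel's fixed point theorem applied to an orbit closure, we may assume that $\cK$ is fixed by a Borel subgroup. Invariance under the torus gives $\cK=\bigoplus_uu\otimes\cK_u$, where $u$ runs over the monomials and $\cK_u\subset\C^I$. Invariance under the operators $x_{i-1}\partial/\partial x_i$ gives $\cK_u\subset\cK_{u'}$ whenever $u\leq u'$.

Call $u$ \emph{deficient} if $\cK_u\neq\C^I$. There are at least $r/R$ deficient monomials. If $u$ is deficient, then so is $(d-1)\lfloor u/(d-1)\rfloor$. Hence there are at least $r/(Rk^M)$ monomials $v$ of degree $e$ whose power $v^{d-1}$ is deficient.

For each such $v$ choose a non-zero vector $(t_\rho)$ annihilating $\cK_{v^{d-1}}$, and put $G_v=\sum t_\rho F_\rho$. The critical locus of $G_v$ is a cone that meets $F^{-1}(0)$ only in the origin, so its dimension is at most $R$. Choose a subspace $W_v\subset\C^n$ of dimension $n-R$ that meets it only in the origin.

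Let $h=\sum_vv\otimes z_v$ be a non-zero element of $\bigoplus_vv\otimes W_v$, and let $v$ be lexicographically largest with $z_v\neq0$. The coefficient of $v^{d-1}$ in $\partial_jF_\rho(h)$ is $\partial_jF_\rho(z_v)$. If $h$ were in $\Psi(\cK)$, then $z_v$ would be a critical point of $G_v$, which it is not. So the cone $\Psi(\cK)$ meets a subspace of dimension at least $(n-R)r/(Rk^M)$ only in the origin. Since $n\geq2R$, this gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplarge}]
Let $\sigma$ be the largest dimension of a subspace $B\subset A_H$ on whose cosets $\lambda\circ f$ is non-degenerate. Put $D=Rk^M$, and let $s_d$ be the sum of the $\rk\lambda_{\rho i}$ with $k_\rho>d$. We claim that for every component $\lambda_{\rho i}$, with $d=k_\rho$,
\begin{equation}\label{eqsigma}
\sigma\geq n\Bigl(\frac{\rk\lambda_{\rho i}}{2D}-2p-2s_d\Bigr).
\end{equation}

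Let $H'$ be the intersection of $H$ with all the $K(\lambda_{\rho'i'})$ for which $k_{\rho'}>d$. Its codimension $p'$ is at most $p+s_d$. Let $Q(h)=\sum_{k_{\rho'}=d}\lambda_{\rho'i}(F_{\rho'}(h))$, and let $Q'$ be the restriction of $Q$ to $(H')^n$. Inside the cone $\Crit(Q')$, the critical points of $Q$ are cut out by $np'$ forms of positive degree. So $\dim\Crit(Q')\leq\dim\Crit(Q)+np'$. By Lemma \ref{lemonedegree}, the codimension $\sigma'$ of $\Crit(Q')$ in $(H')^n$ is at least the right side of \eqref{eqsigma}.

A general subspace $B'\subset(H')^n$ of dimension $\sigma'$ meets $\Crit(Q')$ only in the origin. By Bertini's theorem $Q|_{B'}$ is non-degenerate. Multiplication by $w_i$ is injective on $B'$, since $Q$ factors through it. By Lemma \ref{leminvariance}, the equations of degree greater than $d$ contribute a constant to $\lambda(f(g+w_ih))$ as $h$ varies in $B'$. So this polynomial is $Q(h)$ plus terms of lower degree. Taking $B=w_iB'$ proves \eqref{eqsigma}.

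Put $x=\sigma/n+2p$. Then \eqref{eqsigma} says that $\rk\lambda_{\rho i}\leq2Dx+4Ds_d$. There are at most $(m+1)R$ components of degree $d$, so
\[s_{d-1}+x\leq5(m+1)RD\,(s_d+x).\]
We start from $s_k=0$ and use this once for each of the $\nu$ degrees that occur. The result is $r=s_1\leq\Delta x$, as required.
\end{proof}

\subsection{Dimension estimates}
We now convert non-degeneracy into vanishing of cohomology.

\begin{lemma}\label{lemmorse}
Let $H\subset S_e$ have codimension at most $p$, and let $\Psi\subset A$ be a closed semialgebraic set invariant under $A_H$. If $\lambda$ has charge $r$, then
\[\tau\bigl(\{g\in\Psi:\re\lambda(f(g))\leq0\}\bigr)\leq\dim_\R\Psi-n\max(0,r/\Delta-2p).\]
\end{lemma}

\begin{proof}
Take $B$ as in Proposition \ref{proplarge}, of dimension $\sigma$, and project to $\Psi/B$. This has real dimension $\dim_\R\Psi-2\sigma$. So it suffices to show that $\tau(\{\re Q\leq0\})\leq\sigma$ for a non-degenerate polynomial $Q$ on $\C^\sigma$. By duality, this says that $H_i(\C^\sigma,\{\re Q>0\})=0$ for $i<\sigma$.

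The norm of the gradient of $Q$ tends to infinity at infinity. So $Q$ has finitely many critical points, and Morse theory applies to $-\re Q$. For small $t>0$ the set $\{\re Q>0\}$ deformation retracts onto $\{\re Q\geq t\}$. Near each critical point outside this set, add to $Q$ a small general linear form, cut off by a bump function. The new critical points are those of the real part of a holomorphic Morse function, so they have index $\sigma$. Thus up to homotopy $\C^\sigma$ is obtained from $\{\re Q\geq t\}$ by attaching $\sigma$-cells.
\end{proof}

\begin{definition}
For a locally compact space $T$ with a map $T\to A$, written $t\mapsto g_t$, let
\[\cX(T)=\{(t,\lambda)\in T\times E^*:\re\lambda(f(g_t))\leq0\}.\]
\end{definition}

Let $T_V\subset T$ be the preimage of $V$. The fibers of $\cX(T)\to T$ are equal to $E^*$ over $T_V$, and are closed half-spaces elsewhere. So restriction to $T_V\times E^*$ gives an isomorphism
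\begin{equation}\label{eqfourier}
H^i_c(\cX(T))\cong H^{i-2b}_c(T_V),
\end{equation}
which is natural for open inclusions.

\begin{lemma}\label{lemcut}
Let $H\subset S_e$ have codimension at most $p$, and let $\Psi\subset A$ be a closed algebraic set invariant under $A_H$. Then $\dim(V\cap\Psi)\leq\dim\Psi-b+\Delta^2p/2$.
\end{lemma}

\begin{proof}
Filter $\cX(\Psi)$ by the charge of $\lambda$. By \eqref{eqfourier}, Proposition \ref{propcount} and Lemma \ref{lemmorse},
\[2\dim(V\cap\Psi)+2b\leq2\dim\Psi+\max_{r\geq0}\bigl(2cr-n\max(0,r/\Delta-2p)\bigr).\]
Since $n\geq2c\Delta$, the maximum is attained at $r=2\Delta p$. It equals $4c\Delta p\leq\Delta^2p$.
\end{proof}

\begin{proposition}\label{propdim}
\begin{enumerate}[(i)]
\item The cone $V$ is a complete intersection of dimension $a-b$.
\item For $p\leq e+1$, the elements of $V$ that vanish at $p$ given distinct points have codimension at least $np/2$ in $V$.
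\item The set $U\setminus U'$ has codimension greater than $e/2$ in $V$.
\item The space $U'$ is simply connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is Lemma \ref{lemcut} with $\Psi=A$ and $p=0$. For (ii), let $H$ consist of the forms vanishing at the points, and let $\Psi$ consist of the $g\in A$ vanishing there. Then $\Psi$ has codimension $np$, and $np-\Delta^2p/2\geq np/2$.

For (iii), note that each $g\in U\setminus U'$ is a critical point of $\lambda\circ f$ for some $\lambda\neq0$. Let $r$ be the charge of $\lambda$. Suppose that $r\leq e/2$, take $Z$ as in Proposition \ref{propsmall}, and trivialize $L$ on $Z$. The restriction $A\to\cO_Z^n$ is surjective. So is the derivative $\cO_Z^n\to\cO_Z^R$ of $F$ at $g|_Z$, because $g$ takes values in $X^\circ$. So $g$ is not a critical point of $\lambda\circ f$, a contradiction. Hence $r>e/2$.

By Proposition \ref{proplarge} with $p=0$, the set $\Psi=\Crit(\lambda\circ f)$ has finite intersection with every coset of a subspace of dimension at least $nr/\Delta\geq\Delta^2r$. So it has codimension at least $\Delta^2r$ in $A$. It is invariant under $A_{K_\lambda}$, so by Lemma \ref{lemcut} the set $V\cap\Psi$ has codimension at least $\Delta^2r/2$ in $V$. The union of these sets over all $\lambda$ of charge $r$ has codimension at least $(\Delta^2/2-c)r\geq r$. This proves (iii).

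By (ii) the set $V\setminus U$ has codimension at least $n/2-m$. So $V\setminus U'$ has codimension at least three. Since $V$ is contractible, (iv) follows from Theorem \ref{thmhamm}.
\end{proof}

\section{Stability for a fixed line bundle}\label{secstab}
We put $l=\lfloor e/(8\Delta)\rfloor$, so that $l\geq4$. The goal of this section is the following theorem.

\begin{theorem}\label{thmfixed}
The inclusion $U'\hookrightarrow\Gamma_L$ is $(l-2)$-connected.
\end{theorem}

The argument has three steps:
\begin{enumerate}[(i)]
\item we resolve the condition that $g$ has no zero by at most $l$ particles, and the condition $f(g)=0$ by a functional,
\item we show that the functionals of non-zero charge do not contribute in a range,
\item we recognize what remains as a resolution of the complement of a discriminant.
\end{enumerate}

\subsection{The bounded charge resolution}
Let $\mathcal M$ be the space of measures $\mu=\sum t_i\delta_{y_i}$ on $Y$, with $t_i\geq0$ and at most $l$ atoms, in the weak topology. It is a space of particles whose labels add when they collide. The moments of order at most $2l$, with respect to a real algebraic embedding of $Y$, identify $\mathcal M$ with a closed semialgebraic set. It is filtered by the number of atoms, and the measures with exactly $p$ atoms form a set of real dimension $(2m+1)p$.

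\begin{definition}
For a closed semialgebraic set $T\subset A$ and $C'\in\{C,C_0\}$, let
\[T[C']=\{(g,\mu)\in T\times\mathcal M:g(y)\in C'\text{ for all }y\in\supp\mu\}.\]
Let $P$ and $P_0$ be the open sets of those $g\in A$ that take no value in $C$ and $C_0$ respectively.
\end{definition}

The set $T[C']$ is closed in $T\times\mathcal M$. If $g$ takes no value in $C'$, then $\mu=0$. So we can regard $P\subset A[C]$ and $P_0\subset A[C_0]$ as open subsets. Since $C\cap F^{-1}(0)=\{0\}$, we have $U=V\cap P$, which is open in $V[C]$. Our resolution of $U$ is the space $\cX(A[C])$.

\begin{lemma}\label{lemtruncation}
\begin{enumerate}[(i)]
\item We have $\tau(V[C]\setminus U')\leq2(a-b)-l$.
\item We have $\tau(A[C_0]\setminus P_0)\leq2a-l$.
\item The set $A[C]\setminus A[C_0]$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T$ and $C'$ as above, let $T^\circ$ consist of the $g\in T$ taking no value in $C'$. Let $T^+$ be the set of tuples $(g,y_0,\ldots,y_l)$ with $g\in T$, the $y_i$ distinct, and all $g(y_i)\in C'$. Stratify $T\setminus T^\circ$ compatibly with the image of $T^+$. Over a point outside this image, the fiber of $T[C']$ is $[0,\infty)^p$ with $1\leq p\leq l$, which is null. The part of $T[C']$ over the image is a semialgebraic image of $T^+\times[0,\infty)^l$. Hence
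\[\tau(T[C']\setminus T^\circ)\leq\dim_\R T^++l.\]

For $(T,C')=(V,C)$, Proposition \ref{propdim}(ii) gives $\dim_\R T^+\leq2(a-b)-(n-2m)(l+1)$. Together with Proposition \ref{propdim}(iii), this proves (i). For $(T,C')=(A,C_0)$, evaluation at $l+1$ points is surjective, so $\dim_\R T^+\leq2a-(n-R-2m)(l+1)$. This proves (ii).

For (iii), project to $\mathcal M$. The fiber over a measure with $p$ atoms is the product of $C^p\setminus C_0^p$ and a vector space. This is filtered by products with a factor $C\setminus C_0$, so it is null.
\end{proof}

\subsection{A vanishing argument for non-zero charge}
We first look at a single particle of a functional. Let $\lambda$ have charge $0<r\leq e/2$, and choose $Z$ as in Proposition \ref{propsmall} of minimal length. After trivializing $L$ on $Z$, we can write $\lambda$ as a sum of functionals $\lambda_z$ on $\cO_{Z,z}^R$, one for each point $z$ of $Z$.

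\begin{lemma}\label{lemparticle}
For every $z\in Z$ and $t\in\R$, the set $\{x\in\cO_{Z,z}^n:x(z)\in N,\ \re\lambda_z(F(x))\leq t\}$ is null.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be a non-zero element of the socle of $\cO_{Z,z}$. By minimality of $Z$, the functional $v\mapsto\lambda_z(\varepsilon v)$ on $\C^R$ is non-zero. If $\cO_{Z,z}=\C$, then by Lemma \ref{lemcones}(i) our set is the product of $X^\circ$ and a closed half-space.

Otherwise $\varepsilon$ lies in the maximal ideal, so $F(x+\varepsilon v)=F(x)+\varepsilon\,dF_{x(z)}(v)$ for $v\in\C^n$. Since $F$ is a submersion on $N$, the non-empty fibers of the projection of our set to $(\cO_{Z,z}/\varepsilon)^n$ are closed half-spaces.
\end{proof}

The locus $\lambda=0$ in $\cX(A[C])$ is a copy of $A[C]$.

\begin{proposition}\label{propvanishing}
We have $\tau(\cX(A[C])\setminus A[C])\leq2a-l$.
\end{proposition}

\begin{proof}
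Let $\lambda$ have charge $r>0$, and let $\cX_\lambda=\{(g,\mu)\in A[C]:\re\lambda(f(g))\leq0\}$. By Proposition \ref{propcount} it suffices to prove that
\begin{equation}\label{eqgoal}
\tau(\cX_\lambda)\leq2a-l-2cr.
\end{equation}

\emph{Large charge.} Suppose that $r>e/2$, so that $l\leq r/(4\Delta)$. For fixed $\mu$, the set of $g$ with $g(\supp\mu)\subset C$ is invariant under $A_H$, where $H$ consists of the forms vanishing on $\supp\mu$. This $H$ has codimension at most $l$. Projecting to $\mathcal M$ and applying Lemma \ref{lemmorse}, we get
\[\tau(\cX_\lambda)\leq(2m+1)l+2a-n(r/\Delta-2l)\leq2a+r-\Delta^2r/2.\]
This implies \eqref{eqgoal}.

\emph{Small charge.} Suppose that $r\leq e/2$. Take $Z$ as above, and let $s$ be its number of points, so that $1\leq s\leq r$. Write $\mu=\mu'+\mu''$, where $\mu''$ is supported on $Z$ and $\mu'$ is supported off $Z$. Filter $\cX_\lambda$ by the number $p$ of atoms of $\mu'$. On each piece $\mu'$ depends continuously on $\mu$, and it varies in a space of real dimension $(2m+1)p$. Fix $\mu'$, and let $\Phi$ be the corresponding fiber, a space of pairs $(g,\mu'')$.

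Since $p+r\leq e$, the restriction
\[A\to(\C^n)^p\times\prod_{z\in Z}\cO_{Z,z}^n\]
to $\supp\mu'$ and $Z$ is surjective. So we can use these factors as independent coordinates on $A$. Fixing all coordinates except those in $\cO_{Z,z}^n$ and applying Lemma \ref{lemparticle}, we obtain:
\begin{itemize}
\item[$(*)$] Let $z\in Z$. A set defined by $g(z)\in N$, by $\re\lambda(f(g))\leq0$, and by requiring $g$ to take values in $C$ at some other points of $Z\cup\supp\mu'$, is null.
\end{itemize}

Suppose first that $p+s\leq l$, so that the bound on the number of atoms does not constrain $\mu''$. Pick $z\in Z$. The closed subset of $\Phi$ where $g(z)\in C$ is a product with $[0,\infty)$, since the mass at $z$ is arbitrary. Its complement is null, by $(*)$ applied to each fixed $\mu''$. So $\Phi$ is null.

Suppose next that $p>l-s$. Filter $\Phi$ according to the support $Z''$ of $\mu''$. Each piece is the product of $(0,\infty)^{Z''}$ and
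\[\{g:g(Z'')\subset C,\ g(\supp\mu')\subset C,\ \re\lambda(f(g))\leq0\}.\]
By $(*)$ we can drop the conditions at the points of $Z''$, one at a time, without changing the compactly supported cohomology. The set that remains has the form $C^p\times\Omega$, where $(\C^n)^p\times\Omega=\{g\in A:\re\lambda(f(g))\leq0\}$. Lemma \ref{lemmorse} gives $\tau(\Omega)\leq2a-nr/\Delta-2np$, and we know that $\tau(C)\leq n+R$. Hence
\[\tau(\Phi)\leq s+2a-\Delta^2r-(n-R)p.\]
Now we let $\mu'$ vary. Since $n-R-(2m+1)\geq1$ and $p>l-s$, we obtain
\[\tau(\cX_\lambda)\leq2a-\Delta^2r+2s-l.\]
As $s\leq r$, this implies \eqref{eqgoal}.
\end{proof}

\subsection{Comparison with continuous sections}
We can now trade the equations for an open condition.

\begin{proposition}\label{proplefschetz}
The inclusion $U'\hookrightarrow P_0$ induces an isomorphism on $H_*(-;\Z)$ for $*\leq l-2$.
\end{proposition}

\begin{proof}
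The map $f$ is a submersion along $U'$. So $U'$ has an open neighborhood $\Theta\subset P$ with a diffeomorphism
\[\Theta\cong\{(u,v)\in U'\times E:|v|<\epsilon(u)\}\]
under which $f$ is the projection to $E$. Here $\epsilon$ is a positive continuous function. Consider the commutative diagram
\[\xymatrix{
H^{i-2b}_c(U')\ar[d]&H^i_c(\cX(\Theta))\ar[l]_-{\cong}\ar[r]\ar[d]&H^i_c(\Theta)\ar[r]\ar[d]&H^i_c(P_0)\ar[d]\\
H^{i-2b}_c(V[C])&H^i_c(\cX(A[C]))\ar[l]_-{\cong}\ar[r]&H^i_c(A[C])\ar[r]&H^i_c(A[C_0]).}\]
The vertical maps and the top right map are extensions by zero. The maps pointing left are \eqref{eqfourier}, and the others are restrictions to closed subsets.

Let $i>2a-l+1$. By Lemma \ref{lemtruncation}, the two outer vertical maps and the bottom right map are isomorphisms. The bottom middle map is an isomorphism by Proposition \ref{propvanishing}. So is the top middle map, because the fibers of $\cX(\Theta)\setminus\Theta\to U'\times(E^*\setminus\{0\})$ are homeomorphic to closed half-spaces. Working from left to right, we conclude that $H^i_c(\Theta)\to H^i_c(P_0)$ is an isomorphism. This map is Poincar\'e dual to $H_{2a-i}(\Theta)\to H_{2a-i}(P_0)$, and $\Theta$ deformation retracts onto $U'$.
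\end{proof}

The next statement is a special case of \cite[Theorem 2.13]{Au1}, for jets of order zero.

\begin{theorem}[Aumonier]\label{thmaumonier}
Let $\mathcal E$ be an $e$-jet ample vector bundle on $Y$, with $e\geq1$. Let $\mathfrak T\subset\mathcal E$ be a closed semialgebraic subset of real codimension at least $2m+2$. The inclusion of the holomorphic sections avoiding $\mathfrak T$ into the continuous sections avoiding $\mathfrak T$ is an isomorphism on integral homology in degrees less than $e$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmfixed}]
The bundle $L^{\oplus n}$ is the tensor product of a globally generated bundle and $e$ very ample line bundles, so it is $e$-jet ample \cite[Example 2.2]{Au1}. The cone $C_0$ defines a closed semialgebraic subset of it, of real codimension at least $n-R$. Let $\Gamma_0$ be the space of continuous sections avoiding this subset.

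By Proposition \ref{proplefschetz} and Theorem \ref{thmaumonier}, the composite $U'\to P_0\to\Gamma_0$ is a homology isomorphism in degrees at most $l-2$. It factors through $\Gamma_L\to\Gamma_0$, which is a weak equivalence by Lemma \ref{lemcones}(iii). Both $U'$ and $\Gamma_L$ are simply connected, so the relative Hurewicz theorem finishes the proof.
\end{proof}

\section{Varying the line bundle}\label{secpic}
In this section we assemble the spaces $U$ over the Picard variety. We follow the strategy that Aumonier \cite{Au2} used for maps to projective space, which he credits in part to Tosteson and Das.

\subsection{Microfibrations}
A map is a \emph{Serre microfibration} if homotopies of disks can be lifted for a short time. Submersions of manifolds are examples. We need the following consequence of \cite[Theorem 1.3]{Ra}, which extends a lemma of Weiss.

\begin{theorem}[Raptis]\label{thmraptis}
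Let $T\to B$ be a Serre microfibration and $T'\to B$ a Serre fibration, and let $j\geq1$. A map $T\to T'$ over $B$ that is $(j+1)$-connected on every fiber is $j$-connected.
\end{theorem}

\subsection{From sections to maps}
We keep the notation of Subsection \ref{subsecsections}.

\begin{theorem}\label{thmprecise}
Let $e\geq e_0$ and $\alpha=\beta_0+e\,c_1(\cO_Y(1))$. The inclusion $\Hol_\alpha(Y,X)\hookrightarrow\Map_\alpha(Y,X)$ is $(\lfloor e/(8\Delta)\rfloor-3)$-connected.
\end{theorem}

\begin{proof}
Choose a Poincar\'e bundle $\mathcal P$ on $Y\times\Pic^\alpha(Y)$. As $L$ varies, the spaces $A$ and $E$ form vector bundles over $\Pic^\alpha(Y)$, since higher cohomology vanishes. The spaces $U'\subset U\subset\Gamma_L$ form families $\cU'\subset\cU\subset\cG$.

The map $\cG\to\Pic^\alpha(Y)$ is a fiber bundle, and $\cU'\to\Pic^\alpha(Y)$ is a submersion. By Theorems \ref{thmfixed} and \ref{thmraptis}, the map $\cU'\to\cG$ is $(l-3)$-connected. By Proposition \ref{propdim}, the space $\cU$ is a local complete intersection in which $\cU\setminus\cU'$ has codimension greater than $e/2$. So $\cU'\to\cU$ is $l$-connected by Theorem \ref{thmhamm}. Hence $\cU\to\cG$ is $(l-3)$-connected.

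This is a map of principal $\C^\times$-bundles, and $\cU/\C^\times=\Hol_\alpha(Y,X)$; see \cite[Section 2]{Au2} for the comparison of topologies. It remains to show that $\cG/\C^\times\to\Map_\alpha(Y,X)$ is a weak equivalence. The fibration sequence $X^\circ\to X\to B\C^\times$ gives a square
\[\xymatrix{\cG/\C^\times\ar[r]\ar[d]&\Map_\alpha(Y,X)\ar[d]\\
\Pic^\alpha(Y)\times B\C^\times\ar[r]&\Map_\alpha(Y,B\C^\times).}\]
It is homotopy cartesian, with vertical homotopy fibers $\Gamma_L$. The bottom map classifies the tensor product of $\mathcal P$ and the universal line bundle. Its source and target are connected and have no homotopy above degree two. It is an isomorphism on $\pi_2=\Z$. On $\pi_1$ it is the isomorphism $H_1(\Pic^\alpha(Y);\Z)\cong H^1(Y;\Z)$ given by $c_1(\mathcal P)$. So the bottom map is a weak equivalence, and hence so is the top map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
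After a general projection, a very ample line bundle of class $q\eta$ embeds $Y$ in $\PP^{2m+1}$. For $j_0$ large, every line bundle of class $\beta+j_0\eta$ is $0$-regular by Kodaira vanishing, hence globally generated. Choose one such $j_0$ in each residue class modulo $q$. Write $j=j_0+qe$ and apply Theorem \ref{thmprecise} with $\beta_0=\beta+j_0\eta$.
\end{proof}

The reduction in the next proof was used by Browning and Heath-Brown \cite{BHB} for rational points.

\begin{proof}[Proof of Corollary \ref{corsmalldegree}]
We may assume that $X$ spans $\PP^{n-1}$, so that its codimension $R$ is less than $\delta$. By \cite{BEL}, a smooth connected subvariety of $\PP^{n-1}$ of degree $\delta$ and codimension $R$ is a complete intersection if $2R\delta\leq n-1$. The degrees of its equations then lie between $2$ and $\delta$. So $\Delta$ is bounded in terms of $m$ and $\delta$, and Theorem \ref{thmmain} applies once $\dim X$ is large.
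\end{proof}

\section{Rational homological stability for spaces of holomorphic maps}\label{secrational}
In this section we compare different degrees. As in \cite[Section 6]{KM}, where the idea is credited to Bendersky and Miller, we use automorphisms that exist only after rationalization. We put $d=\dim X=n-R-1$.

\subsection{Automorphisms of the rationalization}

\begin{lemma}\label{lemauto}
For every $t\in\Q^\times$ there is a self-equivalence of $X_\Q$ that acts on $H^2$ as multiplication by $t$.
\end{lemma}

\begin{proof}
The space $X$ is simply connected, and it is formal by \cite{DGMS}. So every automorphism of the graded ring $H^*(X;\Q)$ is induced by a self-equivalence of $X_\Q$ \cite[Theorem 12.7]{Su}. This ring is the sum of $\Q[\xi]/(\xi^{d+1})$, where $\xi$ is the hyperplane class, and the primitive cohomology in degree $d$, which is annihilated by $\xi$.

We send $\xi$ to $t\xi$. It remains to find an automorphism of the primitive cohomology that multiplies the intersection form by $t^d$. If $d$ is even, we use the scalar $t^{d/2}$. If $d$ is odd, we choose complementary Lagrangian subspaces, multiply one by $t^d$ and fix the other.
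\end{proof}

\begin{proof}[Proof of Theorem \ref{thmrational}]
The homotopy fiber $X^\circ$ of $X\to B\C^\times$ is $2m$-connected. So the components of $\Map(Y,X)$ and $\Map(Y,X_\Q)$ are indexed by $H^2(Y;\Z)$ and $H^2(Y;\Q)$ respectively. Since $Y$ is a finite complex and $X$ is simply connected, the map $\Map_{j\eta}(Y,X)\to\Map_{j\eta}(Y,X_\Q)$ is a rationalization \cite{HMRS}. By Lemma \ref{lemauto}, the spaces $\Map_{j\eta}(Y,X_\Q)$ for $j\geq1$ are all homotopy equivalent. The result now follows from Theorem \ref{thmmain}.
\end{proof}

\subsection{Computation of the first stable homotopy groups}
We end by locating the first degree in which the equations of $X$ are visible.

\begin{corollary}
In the situation of Theorem \ref{thmmain}, for large $j$ the space $\Hol_{\beta+j\eta}(Y,X)$ is connected, and
\[\pi_i(\Hol_{\beta+j\eta}(Y,X))\cong\begin{cases}H^1(Y;\Z)&\text{if }i=1,\\ \Z&\text{if }i=2,\\ 0&\text{if }2<i<d-2m,\\ H_d(X^\circ;\Z)&\text{if }i=d-2m.\end{cases}\]
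The rank of the last group is the dimension of the primitive middle cohomology of $X$.
\end{corollary}

\begin{proof}
By Theorem \ref{thmmain} we may work with continuous maps, and use the fibration sequence $\Gamma_L\to\Map_\alpha(Y,X)\to\Map_\alpha(Y,B\C^\times)$. The space $X^\circ$ is $(d-1)$-connected, and the structure group $\C^\times$ is connected. By obstruction theory $\Gamma_L$ is $(d-2m-1)$-connected, with
\[\pi_{d-2m}(\Gamma_L)\cong H^{2m}(Y;\pi_d(X^\circ))\cong H_d(X^\circ;\Z).\]
The long exact sequence gives the homotopy groups, and the Gysin sequence of $X^\circ\to X$ gives the rank.
\end{proof}

\end{document}
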